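\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\E{\mathcal{E}}
\def\T{\mathbb{T}}
\def\cT{\mathcal{T}}
\def\cK{\mathcal{K}}
\def\cC{\mathcal{C}}
\def\cP{\mathcal{P}}
\def\ii{\mathrm{i}}
\def\bj{\mathbf{j}}
\def\be{\mathbf{e}}
\def\bn{\mathbf{n}}
\def\bc{\mathbf{c}}
\def\bp{\mathbf{p}}
\def\bv{\mathbf{v}}
\def\eps{\varepsilon}
\def\al{\alpha}

\title{How many planets can be unstable at once?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a star and at least three planets in space, with arbitrary masses, in the hierarchical regime. We prove that the Keplerian ellipses of all the planets except the outermost can be driven, simultaneously and independently, through any finite sequence of eccentricities and orientations. Meanwhile the semimajor axis of the outermost planet follows any prescribed sequence of values. Clarke, Fejoz and Guardia had obtained such itineraries for the angular momentum of a single planet, under conditions on the masses and with highly inclined inner planets. Our mechanism is different. The outermost planet makes a sequence of nearly parabolic passages, and the lengths of its excursions serve as controls for the secular dynamics of the others.
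\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Instability in hierarchical systems}

Arnold expected his mechanism of transition chains to operate in celestial mechanics~\cite{Arnold}. Clarke, Fejoz and Guardia confirmed this in the spatial $4$-body problem. They proved in~\cite{CFG1} that the normalised angular momentum of the second planet can follow any finite itinerary in the unit ball, provided that $m_0\neq m_1$ and $m_0+m_1\neq m_2$. In~\cite{CFG2} they removed the second condition and added an arbitrary itinerary for the semimajor axis of the third planet.

Both proofs use a hyperbolic singularity of the secular dynamics of the first two planets. The mutual inclination of these planets therefore has to be large, and the motion of the first planet is dictated by the mechanism. Further planets can be added far away, but they are not controlled.

With three bodies, Capi\'nski and Gidea have given a computer-assisted proof of diffusion in the planar problem~\cite{CG}, and Guardia and Paradela have constructed a symplectic blender in it~\cite{GP}. For the restricted planar problem see~\cite{DKRS,GPS}.

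The present work shows that, with four or more bodies, all the inner planets can be moved at once, and that no condition on the masses is needed.

\subsection{Main results}

Let $n\geq2$ and consider $n+2$ bodies in space,
\[
\ddot x_k=\sum_{i\neq k}m_i\frac{x_i-x_k}{|x_i-x_k|^3},\qquad k=0,\dots,n+1 .
\]
Body $0$ is the star, bodies $1,\dots,n$ are the \emph{inner planets}, and body $n+1$ is the \emph{outer planet}. Let $q_i$ be the position of body $i$ relative to the centre of mass of bodies $0,\dots,i-1$. Its osculating ellipse is described by the semimajor axis $a_i$ and by a point $y_i=(\bj_i,\be_i)$ of
\[
\E=\{(\bj,\be)\in\mathbb R^3\times\mathbb R^3:\ \bj\cdot\be=0,\ |\bj|^2+|\be|^2=1\}\simeq S^2\times S^2 .
\]
Here $\be_i$ is the eccentricity vector and $\bj_i$ is the normalised angular momentum, denoted by $\tilde C_i$ in~\cite{CFG1}.

\begin{theorem}[Main result]\label{thm:main}
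Let $n\geq 2$ and let $m_0,\dots,m_{n+1}>0$ be arbitrary. Prescribe points $y_i^k\in\E$ and numbers $a^k>0$, for $1\le i\le n$ and $0\le k\le N$. For every $\delta>0$ there are times $t_0<\dots<t_N$ and a nonempty open set of solutions, free of collisions on $[t_0,t_N]$, such that
\[
|y_i(t_k)-y_i^k|<\delta,\qquad |a_{n+1}(t_k)-a^k|<\delta\qquad(1\le i\le n,\ 0\le k\le N).
\]
These solutions remain hierarchical: for $t\in[t_0,t_N]$ and $1\le i\le n$,
\begin{equation}\label{eq:hier}
|a_i(t)/a_i(t_0)-1|<\delta,\qquad a_i(t)<\delta\,|q_{i+1}(t)| .
\end{equation}
\end{theorem}

We make four comments.
\begin{enumerate}
\item For $n=2$, keeping only $\bj_2$ gives the main theorem of~\cite{CFG1}, and keeping $(\bj_2,a_3)$ gives that of~\cite{CFG2}. Both now hold for all masses, including four equal ones.
\item The inner planets may start arbitrarily close to circular coplanar motions. Any chosen subset of them can then become retrograde, or nearly radial, and later recover.
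\item The ellipse of the outer planet cannot be prescribed as well. In this regime that planet carries almost all the angular momentum, so its plane hardly moves.
\item The papers~\cite{CFG1,CFG2} also give polynomial bounds on the drifting time, and estimates as the masses of the planets tend to $0$. We obtain neither. Theorem~\ref{thm:main} covers arbitrarily small planets, but the separation of the orbits depends on the masses, and the outer orbit is very eccentric. We also leave open the case of three bodies and that of infinite itineraries.
\end{enumerate}

\subsection{Main ideas of the proof of Theorem~\ref{thm:main}}

Let $a_n\approx1$ and $a_{n-1}\approx\al\to0$. In the limit, bodies $0,\dots,n-1$ merge and a three-body problem remains. When the outer planet is nearly parabolic, a tiny change in the phase of planet $n$ at one passage changes the date of the next passage by an arbitrary amount. This effect goes back to Sitnikov, Alekseev and Moser~\cite{Sitnikov,Alekseev,Moser}. We choose each waiting time on three scales.
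\begin{itemize}
\item On the scale $\al^{-2}$, it fixes the precession of the pericentre of planet $n$ and the secular motion of planets $1,\dots,n-2$.
\item On the scale $\al^{-3/2}$, it fixes the position of planet $n-1$ on its Lidov--Kozai torus.
\item On the scale $1$, it fixes the phase of planet $n$, and hence the next waiting time.
\end{itemize}
The passages themselves slowly change $\bj_n$, in a direction which depends on the pericentre. In turn, $\bj_n$ is the axis about which the other ellipses evolve.

Section~\ref{sec:ave} gives the normal form, and Section~\ref{sec:kozai} shows that the secular system can be steered through its axis. Section~\ref{sec:outer} studies the parabolic manifolds of McGehee and Robinson~\cite{McGehee,Robinson} and their scattering map, in the sense of~\cite{DLS}. The splitting of these manifolds is exponentially small. It has been computed for planar, circular or nearly circular binaries~\cite{GMS,GMPS}, whereas we need all eccentricities and inclinations. From these works we borrow the continuation to a complex singularity, and use it only to show that the splitting is not identically zero. An action identity then yields homoclinic orbits outside an exponentially small set. Section~\ref{sec:chains} builds transition chains avoiding that set, Section~\ref{sec:shadow} shadows them, and Section~\ref{sec:proof} concludes.

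\section{The averaging procedure and the secular Hamiltonian}\label{sec:ave}

In this section we fix the scales and remove the fast angles of planets $1,\dots,n-1$.

\subsection{Setting up the problem}

With $M_i=m_0+\dots+m_i$ and $\mu_i=m_iM_{i-1}/M_i$, the Hamiltonian is
\[
H=\sum_{i=1}^{n+1}\mu_i\Big(\frac{|\dot q_i|^2}2-\frac{M_i}{|q_i|}\Big)-U,\qquad
U=\sum_{i<k}m_im_k\Big(\frac1{|x_k-x_i|}-\frac1{|q_k|}\Big).
\]
Choose units with $M_n=1$, and put $q=q_n$, $Q=M_{n+1}^{-1/3}q_{n+1}$ and $R=|Q|$. If bodies $0,\dots,n-1$ are merged we obtain, up to a constant factor which we also divide out of $H$,
\begin{equation}\label{eq:H3}
H_3=\nu\Big(\frac{|\dot q|^2}2-\frac1{|q|}\Big)+E-V,\qquad E=\frac{|\dot Q|^2}2-\frac1R,\qquad
V=\sum_{l=0,1}\frac{\sigma_l}{|Q-s_lq|}-\frac1R .
\end{equation}
Here $\nu,\sigma_l>0$, $s_l\ne0$, $\sum\sigma_l=1$ and $\sum\sigma_ls_l=0$. The Legendre expansion reads $V=\sum_{m\ge2}B_mP_m(q,Q)$, where $P_m(q,Q)$ is the term of degree $m$ in $q$ of $|Q-q|^{-1}$ and $B_m=\sum\sigma_ls_l^m$. By the Cauchy--Schwarz inequality,
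\begin{equation}\label{eq:CS}
B_4\geq B_2^2>0 .
\end{equation}

A term $-W(\bj,\be)$ in the Hamiltonian moves an ellipse along the volume-preserving vector field
\begin{equation}\label{eq:Mil}
\dot\bj=\bj\times\nabla_\bj W+\be\times\nabla_\be W,\qquad \dot\be=\be\times\nabla_\bj W+\bj\times\nabla_\be W,
\end{equation}
divided by its Delaunay action; see~\cite{TTN}. For a unit vector $\bn$ and a vector $\bv\neq0$, let
\[
K_\bn(y)=-\tfrac12+3|\be|^2-\tfrac{15}2(\be\cdot\bn)^2+\tfrac32(\bj\cdot\bn)^2,\qquad K_\bv=|\bv|^{-3}K_{\bv/|\bv|},
\]
and let $X_\bv$ be the field~\eqref{eq:Mil} of $K_\bv$. The quadrupolar interaction of planets $i$ and $i+1$ in $U$, averaged over both mean anomalies, is a positive multiple of $a_i^2a_{i+1}^{-3}K_{\bj_{i+1}}(y_i)$~\cite{Harrington}.

We take reference values $a_n^0=1$ and $a_{n-1}^0=\al$, and put
\[
\Lambda_i=(a_i^0)^{1/2},\qquad \epsilon_i=(a_i^0)^{3/2}(a_{i+1}^0)^{-3},\qquad L_i=(a_i/a_i^0)^{1/2},\qquad L=L_n .
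\]
Thus $\epsilon_{n-1}=\al^{3/2}$. For $i\leq n-2$ we choose $a_i^0$ so that $\epsilon_i$ is a constant times $\al^2$. The constants are fixed in Section~\ref{sec:proof}. Then $a_i^0/a^0_{i+1}=O(\al^{7/3})$ for $i\le n-2$. Distances are measured in the variables $(L_i,\ell_i,y_i)$, where $\ell_i$ is the mean anomaly, or a mean longitude near circular orbits.

\subsection{The normal form}

Let each $y_i$ range over a compact subset of $\{\bj\neq0\}$, let each $L_i$ be close to $1$, and let $R$ be large with $R|\dot Q|^2$ bounded. Estimates are understood on a fixed complex neighbourhood, whose radii in $Q$ and $\dot Q$ are proportional to $R$ and $R^{-1/2}$.

\begin{proposition}\label{prop:nf}
Fix $r\in\mathbb N$. There is a symplectic change of variables, $O(\al^{3/2})$-close to the identity, after which $H$ is the sum of the Keplerian energies of planets $1,\dots,n-1$, of a remainder whose vector field is $O(\al^r)$, and of
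\[
H_*=H_3-\sum_{i<n}\Lambda_i\epsilon_i(F_i+\tilde F_i).
\]
The function $\tilde F_i$ is $O(R^{-3})$ and does not depend on $\ell_1,\dots,\ell_{n-1}$. The function $F_i$ depends neither on the outer planet nor on $\ell_1,\dots,\ell_n$, and $F_i=c_iL_i^4L_{i+1}^{-6}K_{\bj_{i+1}}(y_i)+O(\al)$ with $c_i>0$. Neither function depends on planets $1,\dots,i-1$.
\end{proposition}

\begin{proof}
Let $U_i$ be the perturbing function of the problem in which bodies $0,\dots,i-1$ are merged. Then $U=U_n+\sum_{i<n}(U_i-U_{i+1})$, and $U_n$ gives $V$. Since dipole terms vanish, $U_i-U_{i+1}=O(\Lambda_i\epsilon_i)$. Up to a relative error $O(\al)$, it is the quadrupolar interaction of planets $i$ and $i+1$.

Consider sums $\sum_i\Lambda_if_i$, where $f_i$ does not depend on planets $1,\dots,i-1$, and depends on the outer planet only through a term $O(R^{-3})$. The Poisson bracket in the variables of planet $k$ carries a factor $\Lambda_k^{-1}$. Hence, for $i\leq k$, the bracket $\{\Lambda_if_i,\Lambda_kf_k\}$ is a term $\Lambda_if$ of the same kind, with $\|f\|\lesssim\|f_i\|\,\|f_k\|$ after an arbitrarily small loss of domain. The bracket with $E$ also preserves this class.

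We now average one angle at a time, as in~\cite{Fejoz}. The frequency of $\ell_k$ is of order $n_k=(a_k^0)^{-3/2}$. Suppose that $\ell_1,\dots,\ell_{k-1}$ have been removed, with $k<n$. The terms depending on $\ell_k$ are cancelled by a Lie transform whose generator has components $f_i=O(\epsilon_i/n_k)$, $i\le k$. The generator commutes with the Keplerian energies of the faster planets. So each component of the new error is smaller by a factor $O(n_{k+1}/n_k)=O(\al^{3/2})$, and finitely many steps remove $\ell_k$.

Finally, remove $\ell_n$ in the same way from the terms which do not involve the outer planet. The generator has components $O(\epsilon_i)$, each step gains $\al^{3/2}$, and the brackets with $V$ go into the $\tilde F_i$.
\end{proof}

Until Section~\ref{sec:proof} we work with $H_*$ at $L_1=\dots=L_{n-1}=1$. We write $y=y_{n-1}$, $w=(y_1,\dots,y_{n-2})$ and $\ell=\ell_n$. Then
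\begin{equation}\label{eq:sec}
\begin{aligned}
\dot y&=\al^{3/2}\big(\kappa_1L^{-6}X_{\bj_n}(y)+O(\al+R^{-3})\big),\\
\dot y_i&=\al^2\big(\lambda_iX_{\bj_{i+1}}(y_i)+O(\al+R^{-3})\big)\qquad(i\le n-2),
\end{aligned}
\end{equation}
where $\kappa_1>0$. The rates $\lambda_i>0$ are at our disposal through the $a_i^0$.

\section{Analysis of the first-order Hamiltonian}\label{sec:kozai}

Here we show that the limit of~\eqref{eq:sec} can be steered through its outermost axis.

The field $X_\bn$ has the commuting first integrals $K_\bn$ and $h=\bj\cdot\bn$. We call $y$ \emph{$\bn$-generic} if both are nonzero at $y$, and if the component of their level set through $y$ is a regular $2$-torus on which the flow is minimal. A \emph{move} with axis $\bn$ is a rotation about $\bn$ or a time-$t$ map of $X_\bn$. It preserves volume, and keeps each $\bn$-generic point on its torus.

\begin{lemma}\label{lem:kozai}
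For each $\bn$, almost every $y$ is $\bn$-generic. Any two ellipses with eccentricities in $(0,1)$ are related by finitely many moves.
\end{lemma}

\begin{proof}
Let $e$, $\iota$ and $\omega$ be the eccentricity, the inclination and the argument of pericentre relative to $\bn$. By~\eqref{eq:Mil}, the node turns at the rate $-h(3+15e^2|\bj|^{-2}\sin^2\omega)$, and
\[
\tfrac d{dt}|\bj|=-\tfrac{15}2e^2\sin^2\iota\,\sin2\omega .
\]
We recall the classical phase portrait, reduced by the rotations about $\bn$~\cite{Lidov,Kozai}. For each sign of $h$, the regular orbits form three connected families. In one of them $\omega$ circulates, and in the other two it librates. Each family accumulates on a separatrix of the saddle $e=0$, $0<h^2<3/5$, where the period tends to infinity. On each family, the advance of the node over one period is therefore an unbounded analytic function. So it is an irrational multiple of $2\pi$ almost everywhere, which proves the first claim.

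Rotations act transitively on the ellipses of a given eccentricity. For a suitable axis, the flow changes the eccentricity at a nonzero rate. The classes of related ellipses are thus open in the connected set $\{0<e<1\}$.
\end{proof}

\begin{proposition}\label{prop:inner}
Consider a finite list of nonempty open subsets of $\E^m$. There are $\lambda_1,\dots,\lambda_m>0$, a piecewise constant unit vector $\bj_{m+1}(t)$, and a solution of
\[
\dot y_i=\lambda_iX_{\bj_{i+1}}(y_i),\qquad i=1,\dots,m,
\]
which visits these sets in order and along which no $\bj_i$ vanishes.
\end{proposition}

\begin{proof}
We may assume that the sets are products. We argue by induction, the case $m=0$ being empty. Take a solution for $m-1$, and cut its time interval at the visits and at the jumps of the control. Fix a small $\eta>0$. We obtain a list of tasks for $y_m$. At each visit, it must lie in a given open set. On each interval where the control equals $\bn$, it must \emph{wait} in $\{\bj\cdot\bn>1-\eta\}$.

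By Lemma~\ref{lem:kozai} there are points $y^0,\dots,y^p$, including in order one point for each task, such that $y^l$ is the image of $y^{l-1}$ under a move with axis $\bn^l$. We let each waiting point be followed by the identity move with axis $\bn$. After a small perturbation of $y^0$, each $y^{l-1}$ is $\bn^l$-generic.

Going backwards, choose small neighbourhoods $O^l$ of $y^l$ such that every orbit of $X_{\bn^l}$ issued from $O^{l-1}$ enters $O^l$ in every time interval of some fixed length. This is possible by minimality and compactness, since the neighbouring tori are invariant.

Now keep $\bj_{m+1}=\bn^l$ until $y_m$ enters $O^l$. For a waiting task, first let the prescribed time elapse. During the wait $\bj_m\cdot\bn$ is conserved, so $|\bj_m-\bn|\le\sqrt{2\eta}$. All the other stages together last $O(1/\lambda_m)$, and during them $|\bj_m|\geq|\bj_m\cdot\bn^l|$ is bounded below. If $\eta$ is small and then $\lambda_m$ is large, $y_1,\dots,y_{m-1}$ stay close to the original solution.
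\end{proof}

\section{The outer dynamics}\label{sec:outer}

This section and the next concern $H_3$ on the energy level $-\nu/2$. The total angular momentum has large norm $G$, and all constants are independent of $G$.

\subsection{The parabolic manifolds}

We describe the outer conic by its energy $E$, the time $T$ since pericentre, its angular momentum $\bc=Q\times\dot Q$ and the direction $\bp$ of its pericentre. The pair $(E,T)$ is canonical and commutes with $(\bc,\bp)$. Put
\[
\xi=(y_n,\bc,\bp),\qquad \Delta=G^3+|T|,\qquad \cP(E)=2\pi(-2E)^{-3/2}.
\]
We only use real points where either $|E|\le\Delta^{-3/2}$, or $-G^{-3}\le E<0$ and $|T|\le\frac34\cP(E)$. There $R\asymp\Delta^{2/3}$. Moreover $(Q,\dot Q)$ is holomorphic, with small relative variation, on the polydisc with radii
\begin{equation}\label{eq:poly}
r_0\Delta^{-2/3}\ \text{ in }E,\qquad r_0\Delta\ \text{ in }T,\qquad r_0\ \text{ in the other variables},
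\end{equation}
for a small $r_0>0$. Indeed, the Kepler scaling reduces this to $\Delta=1$. It then follows by compactness, because the regularised Kepler flow is analytic up to $|\bc|=0$.

Hence $V=O(\Delta^{-2})$ on this polydisc. The energy relation gives $L=1+O(|E|+\Delta^{-2})$, and Cauchy's estimates give
\begin{equation}\label{eq:3b}
\dot\xi=O(\Delta^{-2}),\qquad\dot\ell=1+O(|E|+\Delta^{-2}),\qquad\dot T=1+O(\Delta^{-4/3}),\qquad\dot E=O(\Delta^{-3}).
\end{equation}
Let $W^\pm$ be the set of points whose solution satisfies $|E|<\Delta^{-3/2}$ for all $\pm t\ge0$.

\begin{lemma}\label{lem:wave}
For a small $r_1>0$, the set $W^\pm\cap\{|T|\le r_1G^3\}$ is a graph $E=E^\pm(\xi,\ell,T)$. Along its solutions $E=O(\Delta^{-2})$, the functions $\ell-t$ and $T-t$ are bounded, and $\xi$ tends to a limit $\xi_\pm=\xi(0)+O(G^{-3})$. All this extends holomorphically to $(\xi,\ell)$ within $r_1$ of the real domain and to complex $|T|\le r_1G^3$.

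A real solution starting from $T=0$ with $|E|<\Delta^{-3/2}$ and $E\ne E^+$ reaches $|E|=\Delta^{-3/2}$. At that time $E$ has the sign of the initial value of $E-E^+$.
\end{lemma}

\begin{proof}
Integrate the first three equations of~\eqref{eq:3b} from $t=0$ and the last one from $t=\pm\infty$. This defines a holomorphic operator on the ball of paths which are within $r_1$ of the unperturbed path in $(\xi,\ell)$, within $r_1\Delta$ of it in $T$, and satisfy $|E|<\Delta^{-3/2}$. The operator maps this ball into a ball which is $O(1/G)$ times smaller. By the Earle--Hamilton theorem~\cite{EH}, a holomorphic map sending a ball strictly inside itself has a unique fixed point, which is the limit of the iterates. The fixed point is thus holomorphic in the data, and the estimates follow from~\eqref{eq:3b}.

Since $|\dot E|\ll\Delta^{-5/2}$, forward solutions cross $E=\pm\Delta^{-3/2}$ transversally. So the initial energies leading to each exit form an open set. The two sets contain the two ends of the interval of energies, and omit only $E^+$.
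\end{proof}

The points of $W^-\cap\{T=0\}$ with a given $\xi_-$ form a closed curve $\cC(\xi_-)$, parametrised by $\ell$. A \emph{passage} is a solution in $W^-\cap W^+$ at which this curve crosses from one side of $W^+$ to the other.

We now use Jacobi's reduction of the nodes. Put $\Gamma=L|\bj_n|$ and $|\bc|=G-\nu\Theta$. Let $\omega$ and $-\psi$ be the arguments of the inner and outer pericentres, measured from the common node. The reduced symplectic form is
\[
\nu(dL\wedge d\ell+d\Gamma\wedge d\omega+d\Theta\wedge d\psi)+dE\wedge dT,
\]
and the mutual inclination $\iota$ satisfies
\begin{equation}\label{eq:incl}
\cos\iota=\frac{2G\Theta-\nu\Theta^2-\nu\Gamma^2}{2\Gamma(G-\nu\Theta)} .
\end{equation}
Let $x=(\Gamma,\omega,\Theta,\psi)$ range over $D=\{\eta_0\le\Gamma\le1-\eta_0,\ |\Theta|\le(1-\eta_0)\Gamma\}$, with $\eta_0$ small and fixed. The proof of Lemma~\ref{lem:wave} applies in these coordinates. It gives $W^\pm$ as graphs $L=L^\pm(x,\ell,T)$, with limits $x_\pm(x,\ell,T)$. We define the \emph{scattering map} and the \emph{splitting function} by
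\[
S=x_+(\cdot,0,0)\circ x_-(\cdot,0,0)^{-1},\qquad F\big(x_-(x,\ell,T),\ell,T\big)=(L^--L^+)(x,\ell,T).
\]
We omit $T$ when it is $0$. The involution $\varrho$ which changes the signs of $\omega,\psi,\ell,T$ reverses the flow. So it exchanges $W^+$ and $W^-$, and
\begin{equation}\label{eq:rev}
\varrho S\varrho=S^{-1}.
\end{equation}

\subsection{Splitting of the parabolic manifolds}

Call $x\in D$ a \emph{trap} if $F(x,\cdot)$ does not take both signs.

\begin{proposition}\label{prop:traps}
There are arbitrarily large $G$, and for each of them a number $0<\eps\le e^{-cG^3}$, with the following properties. The $\eps^{1/4}$-neighbourhood of the set of traps has measure at most $\eps^{1/5}$. If $x$ is not a trap, there is a passage with $x_-=x$ and $|x_+-S(x)|\le\eps^{1/2}$.
\end{proposition}

\begin{lemma}\label{lem:nonzero}
There are arbitrarily large $G$ for which $F$ is not identically zero on $D\times\T$.
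\end{lemma}

\begin{proof}
Otherwise the analytic graphs $W^\pm$ agree on an open set, and therefore everywhere. In particular they agree on planar data with a circular inner orbit. We continue this identity to complex data.

In the plane, write $Q=Re^{\ii\varphi}$, $C=R^2\dot\varphi$, $p=R\dot R$, and
\[
R_0=\tfrac12(p^2+C^2)=R+ER^2,\qquad g=\varphi-2\arctan\frac pC,\qquad z=\tfrac16(p-\ii C)^2(p+2\ii C).
\]
In the variables $(z,C,g,E)$ we have $Re^{\pm\ii\varphi}=\frac R{2R_0}e^{\pm\ii g}(C\pm\ii p)^2$ and
\begin{gather*}
\dot C=V_\varphi,\qquad \dot E=\frac{pRV_R+CV_\varphi}{R^2},\qquad \dot g=\frac{pV_\varphi-CE-CRV_R}{R_0},\\
\dot z=1+E(R+2R_0)+R_0RV_R+C(p-\ii C)V_\varphi .
\end{gather*}
Take the inner orbit $q=e^{\ii t}$ and the initial data $C=G$, $z=-\ii\sigma$, $e^{-\ii g}=\beta$. Start from the real point $\sigma=G^3/3$, $\beta=1$. Decrease $\beta$ to $G^{-5/4}$, and then decrease $\sigma$ to $1$.

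The unperturbed path is $z=t-\ii\sigma$. Consider the tube around it in which $z$ has small relative variation, $ER$ is small, and the other variables have small variation. In this tube $|R|\asymp(G|z|)^{1/2}+|z|^{2/3}$ and $|p|+G\asymp|R|^2/|z|$. The Hermitian norm $\|Q\|$ is $O(G^{3/4}+G^{1/4}|z|)$ for $|z|\le G^3$, and $O(G^{5/4}|R|)$ beyond. Thus $\|Q\|=o(|R|^2)$, and the Legendre series converges. So $V$, $RV_R$, $V_\varphi$ and $\nabla_qV$ are $O(\|Q\|^2|R|^{-5})=O(b)$, where
\[
b=G^{-1}|z|^{-5/2}+G^{-2}|z|^{-1/2}\quad(|z|\le G^3),\qquad b=G^{5/2}|z|^{-2}\quad(|z|>G^3).
\]
If $|E|\le Ab$ with $A$ a large constant, then $\dot E=O(b/|z|)$ with a constant independent of $A$. Also $\dot z-1=O(b|R|)$ and $\dot g=O(b|R|/|z|)$, and the remaining equations are perturbed by $O(b)$. As $G\to\infty$,
\[
\sup b|R|\to0,\qquad\int_{\mathbb R}\Big(b+\frac{b|R|}{|z|}\Big)dt\to0,\qquad\int_{|t|}^\infty\frac b{|z|}\lesssim b(t).
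\]
The fixed point argument of Lemma~\ref{lem:wave} therefore applies along the whole path of data. It continues $E^\pm$ analytically, and the solutions are $o(1)$-close to the unperturbed ones in the norm of the tube.

At the final data, $E^--E^+=\int_{\mathbb R}\dot E\,dt$, where the two half-lines are integrated along the two solutions. For fixed $t$ we have $R^2\sim2\ii Gz$, $p\sim\ii G$ and $q\cdot Q\sim G^{3/4}e^{\ii t}$. Hence $GV\to\frac32B_2e^{2\ii t}(2\ii z)^{-5/2}$ and $\dot E\sim-\frac52V/z$. Since $G\dot E=O(|z|^{-3/2})$, the quantity $G(E^--E^+)$ converges to a nonzero multiple of
\[
\int_{\mathbb R}e^{2\ii t}(1+\ii t)^{-7/2}dt=\frac{2\pi\,2^{5/2}e^{-2}}{\Gamma(7/2)}\ne0 .
\]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:traps}]
Take $G$ as in Lemma~\ref{lem:nonzero}, and let $\eps=\max_{D\times\T}|F|$. Then $0<\eps\lesssim G^{-6}$. Below, $\|\cdot\|_1$ and $\|\cdot\|_2$ are norms in $\ell$ for fixed $x$.

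\emph{The action identity.} Transport two vectors tangent to $W^\pm$ up to $t=\pm\infty$. By Lemma~\ref{lem:wave} and Cauchy's estimates, their $L$ and $E$ components tend to $0$, while their $\ell$ and $T$ components stay bounded. So the symplectic form on $W^\pm$ is $\nu\,x_\pm^*(d\Gamma\wedge d\omega+d\Theta\wedge d\psi)$. On $T=0$, the fibres of $x_\pm$ are therefore the closed characteristics. In other words, they are the critical loops $\ell\mapsto x(\ell)$ of
\[
\mathcal A^\pm=\oint\Gamma\,d\omega+\Theta\,d\psi+L^\pm d\ell .
\]
Each family of fibres is connected, so it has a single critical value. The two values are equal, because $\varrho$ exchanges the families.

Let $\gamma^-$ be the fibre $\{x_-=x\}$, and let $\gamma^+$ be the fibre of $x_+$ which meets it at $\ell=0$. They solve Hamilton's equations for $-L^-$ and $-L^+$, with time $\ell$. By Gronwall's lemma, their distance in $W^{1,1}$ is $O(\|\partial_xF\|_1)$. Hence $x_+=S(x)+O(\|\partial_xF\|_1)$ on $\gamma^-$. Since $\gamma^+$ is critical for $\mathcal A^+$,
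\begin{equation}\label{eq:action}
\oint F\,d\ell=\mathcal A^-(\gamma^-)-\mathcal A^+(\gamma^-)=\mathcal A^+(\gamma^+)-\mathcal A^+(\gamma^-)=O(\|\partial_xF\|_1^2).
\end{equation}

\emph{The measure of the traps.} Use $\Theta/\Gamma$ as a coordinate, and cover $D$ by a fixed number of small cubes contained in it. Put $d=\log^3(1/\eps)$. On each cube, approximate $F$ in $C^1$ within $e^{-d}$ by a function $f$ of degree $O(d)$, polynomial in $x$ and trigonometric in $\ell$. Markov's inequality gives $|\partial_xF|\lesssim d^2\eps$. As $F(x,\cdot)$ is analytic, the assertion on passages follows.

At a trap, \eqref{eq:action} gives $\|F\|_1\lesssim d^2\eps\|\partial_xF\|_1$. Since $\|f\|_2\lesssim d\|f\|_1$, all traps lie in the set where the polynomial
\[
\Pi(x)=\|f\|_2^2-\eps\|\partial_xf\|_2^2-e^{-d}
\]
is nonpositive. Suppose that $\Pi\le0$ on a whole subcube of side $\eps^{1/4}$. On that subcube, Markov's inequality gives $\sup\|\partial_xf\|^2_2\lesssim d^4\eps^{-1/2}\sup\|f\|_2^2$. Thus $\sup\|f\|_2^2\le2e^{-d}$, and $|F|\le e^{-d/3}$ there.

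On the other hand, $|F|\le1$ on a fixed complex neighbourhood of $D$. Apply the two-constants theorem on the lines through the centre of the subcube. A segment of length $\eps^{1/4}$ has harmonic measure at least $c/\log(1/\eps)$. We get $\eps\le\exp(-c'\log^2(1/\eps))$, which is false.

So every such subcube contains a point with $\Pi>0$, and every trap is within $O(\eps^{1/4})$ of $\{\Pi=0\}$. In a fixed cube of $\mathbb R^4$, the $\rho$-neighbourhood of the zero set of a nonzero polynomial of degree $O(d)$ has volume $O(d^4\rho)$~\cite{Wongkew}. This gives the bound on the measure.

\emph{Exponential smallness.} Let $x$ not be a trap, and fix $\ell$. A passage with $x_-=x$ takes the phase $\ell$ about once every $2\pi$ units of time. So the bounded holomorphic function $F(x,\ell,\cdot)$ on $|T|\le r_1G^3$ has at least $cG^3$ zeros in the disc of half that radius. By Jensen's formula, $|F(x,\ell,0)|\le2^{-cG^3}$. Such points $x$ are $O(\eps^{1/4})$-dense, whence $\eps\le2^{-cG^3}+O(d^2\eps^{5/4})$.
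\end{proof}

\subsection{The scattering map}

Write $S-\mathrm{Id}=(S_\Gamma,S_\omega,S_\Theta,S_\psi)$, $e^2=1-\Gamma^2$, and
\[
\cK=\frac{\pi B_2}{2\nu|\bc|^3}\Big(-\frac12+3e^2-\frac{15}2e^2\sin^2\iota\,\sin^2\omega+\frac32\Gamma^2\cos^2\iota\Big).
\]

\begin{lemma}\label{lem:scat}
On a fixed complex neighbourhood of $D$,
\[
S-\mathrm{Id}=(\partial_\omega\cK,-\partial_\Gamma\cK,0,-\partial_\Theta\cK)+G^{-5}Y+O(G^{-6}),
\]
where $Y$ is bounded and changes sign under $\omega\mapsto\omega+\pi$. At real points with $|\sin2\psi|\ge\frac12$, the coefficient of $e^{4\ii\omega}$ in $S_\Theta$ has modulus $\asymp G^{-7}$.
\end{lemma}

\begin{proof}
In~\eqref{eq:3b}, a time derivative at fixed $\ell$ gains a factor $\Delta^{-1}$. So two steps of averaging in $\ell$ replace $V$ by its mean $\bar V=\sum\bar V_m$ at $L=1$, with relative errors $O(\Delta^{-2})$. The change of variables tends to the identity at infinity. Up to $O(G^{-9})$, the map $S$ is thus given by the averaged system on the level $E=\bar V$.

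Along a parabola with true anomaly $\phi$ we have $1/R=(1+\cos\phi)/|\bc|^2$ and $dt=R^2d\phi/|\bc|$. Hence $\bar V_m$ contributes $O(G^{1-2m})$ at first order, and iterated terms are bounded by the products of these sizes. The integral of $\bar V_2$ is $\nu\cK$, and $\bar V_3$ is odd in $\be$. This proves the expansion.

Up to $O(G^{-8})$, the fourth harmonic of the change of $|\bc|$ comes from $\bar V_4$ at first order and from $\bar V_2$ at second order. We compute in an inertial frame, where varying $\omega$ rotates $\be$ and fixes $\bj$ and the incoming parabola. The second-order term is a sum of two parts. The part due to the variation of $(\bj,\be)$ is, by~\eqref{eq:Mil}, a polynomial of degree $3$ in $(\bj,\be)$, so it has no fourth harmonic. The other part is that of a particle of zero energy in the frozen potential $1/R+\bar V_2$.

For such a particle, let $A_1(\bv)$ be the first-order change of $|\bc|$ due to $P_4(\bv,\cdot)$. Let $A_2(\bv)$ be the second-order change due to $P_2(\bv,\cdot)$. Both are quartic polynomials in $\bv$, and we claim that $A_2=-A_1$. As in satellite theory~\cite{Vinti}, compare with two fixed centres of mass $\frac12$ at $\pm\bv$, whose potential is $1/R+P_2+P_4+\cdots$. This problem has Euler's first integral
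\[
|\bc|^2-|\bv\times\dot Q|^2+\bv\cdot\Big(\frac{Q+\bv}{|Q+\bv|}-\frac{Q-\bv}{|Q-\bv|}\Big),
\]
which reduces to $|\bc|^2$ at both ends of an orbit of zero energy. So $|\bc|$ has no net change, and the terms of degree $4$ in $\bv$ give the claim.

Write $q=\zeta e^{\ii\omega}\bv+\text{c.c.}$ with $\bv=(\bn_1-\ii\bn_2)/2$. Here $(\bn_1,\bn_2)$ is an orthonormal basis of the inner plane, with $\bn_1$ on the node. The coefficient of $e^{m\ii\omega}$ in $\bar V_m$ is $B_m\langle\zeta^m\rangle P_m(\bv,Q)$, and the Keplerian means are $\langle\zeta^2\rangle=\frac52e^2$ and $\langle\zeta^4\rangle=\frac{63}8e^4$. The coefficient of $e^{4\ii\omega}$ in $-\nu S_\Theta$ is therefore
\[
\big(\tfrac{63}8B_4-\tfrac{25}4B_2^2\big)e^4A_1(\bv)+O(G^{-8}).
\]
The first factor is positive for all masses, by~\eqref{eq:CS}. Since $\bv\cdot\bv=0$, we have $P_4(\bv,Q)=\frac{35}8(\bv\cdot Q)^4R^{-9}$. So, up to nonzero numerical factors, $|\bc|^7A_1(\bv)$ equals
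\[
\partial_\psi\int_{-\pi}^\pi(1+\cos\phi)^3\big(\cos(\phi-\psi)-\ii\cos\iota\,\sin(\phi-\psi)\big)^4d\phi
\ \propto\ \sin^2\iota\,\big(2\cos\iota\cos2\psi+\ii(1+\cos^2\iota)\sin2\psi\big).\qedhere
\]
\end{proof}

\section{Constructing transition chains}\label{sec:chains}

A \emph{transition chain} is a finite sequence of passages in which each $\xi_-$ is obtained from the preceding $\xi_+$ by rotating $\be_n$ about $\bj_n$. The goal of this section is the following statement.

\begin{proposition}\label{prop:chain}
Let $\bj^1,\dots,\bj^p$ be points of the unit ball and let $\delta>0$. For arbitrarily large $G$, there is a transition chain whose outgoing vectors $\bj_n$ pass $\delta$-close to these points in order.
\end{proposition}

Let $\Gamma^l=|\bj^l|$, and let $\Theta^l$ be the component of $\bj^l$ along the total angular momentum. We may assume that $0<|\Theta^l|<\Gamma^l<1$. Put $\Theta_0=\max|\Theta^l|$, fix $\max\Gamma^l<\Gamma_1<\Gamma_0<1$, and take $\eta_0$ small.

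Let $u=(\Gamma,\Theta,\psi)$, and let $\Phi_\omega(u)$ be the $u$-component of $S(u,\omega)$. We regard $\omega$ as a control. A \emph{loop} at $u$ is a sequence of controls which brings $u$ back to itself. The word ``polynomial'' means bounded by a fixed power of $G$.

\begin{lemma}\label{lem:loop}
For $G$ large and $|\Theta|\le\Theta_0$, there is a loop of polynomial length at $(\Gamma_0,\Theta,0)$ which stays away from $\partial D$ and has the following properties.
\begin{enumerate}
\item The derivatives of its partial compositions, and their inverses, are polynomial.
\item The derivative of its endpoint with respect to three of its controls has a polynomial inverse.
\item If $\Theta=\Theta^l$, it can be chosen to contain $O(G^3)$ consecutive steps during which $\psi$ makes a full turn and $(\Gamma,\Theta)=(\Gamma^l,\Theta^l)+o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $v=|\Theta|+1/G$. Lemma~\ref{lem:scat} and~\eqref{eq:incl} give
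\begin{equation}\label{eq:steps}
S_\Gamma=-G^{-3}b_2\sin2\omega+O(G^{-5}),\qquad S_\psi=G^{-3}(b_0+b_1\cos2\omega)+O(G^{-5}),\qquad S_\Theta=O(G^{-5}).
\end{equation}
The $b_i$ depend only on $(\Gamma,\Theta)$, with $b_2\asymp1$, $b_0=O(v)$ and
\[
b_1=-\frac{15\pi B_2e^2G^3}{8\nu}\,\partial_\Theta\frac{\sin^2\iota}{|\bc|^3}=\frac{15\pi B_2e^2}{4\nu\Gamma^2}\Big(\Theta-\frac{2\nu\Gamma^2}G\Big)+O(v/G).
\]
So $|b_1|\asymp v$ for at least one value $\Gamma_*\in\{\Gamma_0,\Gamma_1\}$. For part 3 we may take $\Gamma_*=\Gamma^l$ instead, since $\Theta^l\ne0$. The loop has four stages.

First, bring $\Gamma$ to $\Gamma_*+O(G^{-3})$ in $O(G^3)$ steps with $\omega=\pm\pi/4$. This changes $\Theta$ by $O(G^{-2})=o(v)$.

Second, choose $\omega_*\in\{0,\pi/2\}$ with $|b_0+b_1\cos2\omega_*|\asymp v$. Alternate the controls $\omega_*$ and $\omega_*+\pi$ until $\psi$ has made at least two turns. This takes $O(G^3/v)=O(G^4)$ steps. The terms $Y$ cancel in pairs, so $\Theta$ changes by $O(G^{-2})$ and $\Gamma$ by $o(1)$. At a point where $|\sin2\psi|>3/4$, insert three special controls, to be chosen below.

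Third, land exactly on $\psi\in\pi\mathbb Z$. To do so, append a large fixed number of steps with a common control $\omega\in[0,\pi/2]$. Since $|b_1|\asymp v$, the final value of $\psi$ then ranges over an interval several steps long. This interval contains a multiple of $\pi$ if the second stage is stopped at a suitable moment.

Fourth, note that both ends of this trajectory are fixed by $\varrho$. If $S(u,\omega)=(\hat u,\hat\omega)$, then $\Phi_{-\hat\omega}(\varrho\hat u)=\varrho u$ by~\eqref{eq:rev}. So the reflected trajectory closes the loop. Its controls are $-\hat\omega=-\omega+O(G^{-3})$.

In the variables $(\Gamma,\Theta/v,\psi)$, with $v$ fixed, the derivative of each step is $\mathrm{Id}+O(G^{-3})$. It is $\mathrm{Id}+O(G^{-3}v)$ when the control is within $O(G^{-3})$ of $\frac\pi2\mathbb Z$. All the products are therefore bounded, and so are their inverses. This proves parts 1 and 3.

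For part 2, consider at the chosen point the curve $Z(\omega)=(G^3S_\Gamma,\,G^3S_\psi/v,\,G^6S_\Theta)$. Its second harmonics are
\[
-b_2\sin2\omega+O(G^{-2}),\qquad (b_1/v)\cos2\omega+O(G^{-2}),\qquad O(1).
\]
Its fourth harmonics are $O(G^{-2})$, $O(G^{-2})$ and $\asymp G^{-1}$. So every unit covector $\chi$ satisfies $\max_\omega|\chi\cdot Z'|\gtrsim G^{-1}$. Indeed, use the second harmonic if $\chi_3$ is small, and the fourth otherwise.

Choose $\omega_1,\omega_2,\omega_3$ maximising $|\det(Z'(\omega_1),Z'(\omega_2),Z'(\omega_3))|$. By Cramer's rule, every $Z'(\omega)$ is a combination of these columns with coefficients at most $1$ in modulus. Hence the inverse of this matrix is $O(G)$. By~\eqref{eq:steps}, the derivative of the three consecutive steps with respect to their controls, scaled like $Z$, differs from the matrix by $O(G^{-2})$. Together with part 1, this proves part 2.
\end{proof}

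\begin{proof}[Proof of Proposition~\ref{prop:chain}]
Take $G$ and $\eps$ from Proposition~\ref{prop:traps}. Any power of $G$ is negligible compared with any fixed negative power of $\eps$. Let $\mathcal Z$ be the $\eps^{1/4}$-neighbourhood of the traps. By Fubini's theorem, we can change each control by at most $\eps^{1/10}$ so that the corresponding slice $\{\omega=\text{const}\}$ of $\mathcal Z$ has measure at most $\eps^{1/10}$.

Start a loop from a point $u$ near its base point, add $\theta\in\mathbb R^3$ to its special controls, and call the endpoint $\Psi(u,\theta)$. By Lemma~\ref{lem:loop} there are negative powers $\rho\ll\rho'$ of $G$ with the following property. For $u$ within $2\rho$ of the base point, $\Psi(u,\cdot)$ maps $\{|\theta|<\rho'\}$ diffeomorphically over the ball of radius $2\rho$ around the base point. The bounds of the lemma persist for these $(u,\theta)$.

Call $(u,\theta)$ \emph{bad} if its trajectory meets $\mathcal Z$. By part 1 of the lemma, the bad pairs have measure at most $G^C\eps^{1/10}$. Call $u$ \emph{safe} if its bad values of $\theta$ have measure at most $\eps^{1/30}$. The points which are not safe then have measure at most $\eps^{1/30}$.

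Choose a sequence of loops whose consecutive base points are within $\rho$ of each other, including in order the loops of part 3. We follow them with true passages, starting from a safe point. Suppose that the current point $\tilde u$ is within $\eps^{1/3}$ of a safe point $u$, itself within $\rho$ of the current base point. The values of $\theta$ for which $\Psi(\tilde u,\theta)$ is within $\rho$ of the next base point have measure at least $G^{-C}$. For one of them, $(u,\theta)$ is not bad and $\Psi(\tilde u,\theta)$ is safe for the next loop.

Use these controls. Each true passage differs from $S$ by at most $\eps^{1/2}$. So the true trajectory stays within $G^C\eps^{1/3}<\eps^{1/4}$ of that of $(u,\theta)$. It meets no trap, and each successive passage exists. It ends within $G^C\eps^{1/2}<\eps^{1/3}$ of $\Psi(\tilde u,\theta)$, which closes the induction.

The point $u$ determines $(\bj_n,\bc,\bp)$ up to a rotation about the total angular momentum. Rotating the passages successively, we obtain a transition chain. The longitude of the node is conjugate to $G$. During a passage it changes by $-\nu\partial_G\cK+O(G^{-5})=S_\psi+O(G^{-4})$, the derivative being taken at fixed $|\bc|$. So during the steps of part 3 the node makes a full turn up to $o(1)$, and $\bj_n$ passes $o(1)$-close to $\bj^l$.
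\end{proof}

\section{The shadowing argument}\label{sec:shadow}

We return to $H_*$ and show how to get from one passage to the next. From now on $G$ is fixed and $\al\to0$.

A \emph{family of arcs at} $(\xi,y,w)$ consists of a sequence $\al\to0$ and of holomorphic maps $\gamma_\al$ from a fixed complex neighbourhood of a compact real interval into $\{T=0,\ H_*=-\nu/2\}$. We require that they be real on the interval and converge uniformly to $(\gamma,y,w)$, where $y,w$ are constant and $\gamma$ winds at least twice around $\cC(\xi)$.

\begin{proposition}\label{prop:shadow}
Consider a passage with data $\xi_\pm$ and outgoing vector $\bj$, and put $\bn=\bj/|\bj|$. Let $y$ be $\bn$-generic with torus $\cT$, let $\hat y\in\cT$, and let $\tau>0$. Take a family of arcs at $(\xi_-,y,w)$. Assume that~\eqref{eq:sec}, with $y_{n-1}$ near $\cT$, keeps planets $1,\dots,n-2$ inside the domain of Proposition~\ref{prop:nf} for a time $(\tau+1)\al^{-2}$.

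Then the next returns to $T=0$ of suitable subarcs form, after reparametrisation and along a subsequence, a family of arcs at $(\hat\xi,\hat y,\hat w)$ for some $\hat w$. The point $\hat\xi$ is obtained from $\xi_+$ by rotating $\be_n$ about $\bn$ through the angle $\kappa_2\tau K_\bn(y)|\bj|^{-4}$, where $\kappa_2>0$ depends only on the masses. The connecting solutions have the following properties.
\begin{enumerate}
\item They last $(\tau+o(1))\al^{-2}$, and $y_{n-1}$ stays $o(1)$-close to $\cT$.
\item During the middle third of this time, $\al^2\cP(E)=\tau+o(1)$ and $\bj_n=\bj+o(1)$, and $\be_n$ turns uniformly up to $o(1)$.
\item The derivative of the flow between any two of their points is $O(\al^{-C})$, where $C$ is independent of the order $r$ in Proposition~\ref{prop:nf}.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: coordinates.} The quadrupolar term of planets $n-1$ and $n$ moves $(y,y_n)$ along a field $\al^{3/2}X$. The field $X$ depends analytically on $L$ and on $\rho=\text{const}\cdot\al^{1/2}$, the Delaunay action of planet $n-1$. It has the five first integrals
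\[
\mathbf N=\nu L\bj_n+\rho\bj_{n-1},\qquad (|\mathbf N|-\nu L|\bj_n|)/\rho,\qquad K_{\bj_n}(y).
\]
They are analytic at $\rho=0$, where the second expression equals $\bj_{n-1}\cdot\bj_n/|\bj_n|$. Three commuting flows preserve them: the flow of $X$, the rotation of both ellipses about $\mathbf N$, and the rotation of $\be_n$ about $\bj_n$.

For $\rho=0$, the integrals are independent along the $3$-torus $\cT\times\{\bj_n=\bj\}$, and so are the three fields. Near this torus there are therefore three angles, analytic in $L$ and $\rho$, in which $X$ is linear. Let $I$ consist of the five integrals and $(\bc,\bp)$. Let $\theta$ consist of the three angles and $w$. For $\Delta$ larger than a large constant $\Delta_0$, Proposition~\ref{prop:nf} gives
\begin{equation}\label{eq:far}
\begin{aligned}
\dot I&=\al^{5/2}A+\Delta^{-2}\tilde A,&\dot\theta&=\al^{3/2}\Omega(I,L)+\al^2A+\Delta^{-2}\tilde A,\\
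\dot\ell&=L^{-3}+\al^2A+\Delta^{-2}\tilde A,\qquad&L^{-2}&=1+2E/\nu+\al^2A+\Delta^{-2}\tilde A,\\
\dot T&=1+\Delta^{-4/3}\tilde A,&\dot E&=\Delta^{-3}\tilde A .
\end{aligned}
\end{equation}
Each $A$ is a bounded holomorphic function of $(I,\theta,L)$. Each $\Delta^{-a}\tilde A$ denotes a holomorphic function of all the variables which is $O(\Delta^{-a})$ on the polydiscs~\eqref{eq:poly}.

We shall apply the following estimate to variations of solutions and to differences of solutions. Suppose that the terms $\Delta^{-2}\tilde A$ contribute at most $f(t)$ to $\delta\dot I$ and $\delta\dot\theta$. Apply Gronwall's lemma to $|\delta I|+\al^{1/2}|\delta\theta|$, and then to $|\delta\theta|$. Over a time $O(\al^{-2})$ we obtain
\begin{equation}\label{eq:gron}
\begin{aligned}
|\delta I|&\lesssim|\delta I_0|+\al^{1/2}|\delta\theta_0|+\textstyle\int(f+\al^2|\delta L|),\\
|\delta\theta|&\lesssim|\delta\theta_0|+\textstyle\int\big(f+\al^{3/2}(|\delta I|+|\delta L|)\big).
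\end{aligned}
\end{equation}

\emph{Step 2: the scale $\al^{-2}$.} Choose a parameter interval on which $\gamma$ meets $W^+$ only at one value $s_*$, where it crosses at the given passage. Follow $\gamma_\al(s)$ until $|E|=\Delta^{-3/2}$ or $t=t_1=\al^{-4/5}$, whichever comes first. The final value of $E$ is continuous in $s$. By Lemma~\ref{lem:wave}, it has nonzero limits of opposite signs at the two ends of the interval.

So there is an interval $J$ on which $t_1$ is reached and $\al^2\cP(E(t_1))$ ranges over $[\tau-\eta,\tau+\eta]$. By the same lemma, $J$ shrinks to $s_*$. We let $\eta\to0$ sufficiently slowly.

After $t_1$, and as long as $\Delta\gtrsim t_1$, the energy changes by $O(t_1^{-2})\ll|E|\asymp\al^{4/3}$. At time $t_2=\tau\al^{-2}/2$ we replace $T$ by $T-\cP(E)$, the time relative to the next pericentre. By~\eqref{eq:far}, the solution returns to $T=0$ at time $\vartheta(s)+O(1)$, where
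\[
\vartheta=t_2-T(t_2)+\cP(E(t_2))
\]
and $T(t_2)$ is the value before the replacement. Throughout the excursion, $I$ is within $O(1/\Delta)+o(1)$ of its value at $(\xi_+,y)$. In particular the coordinates remain valid.

By~\eqref{eq:Mil}, the quadrupolar term turns $\be_n$ with angular velocity vector proportional to $-\al^2\nabla_{\bj_n}K_{\bj_n}$. Since $K_\bv$ is homogeneous of degree $-3$ in $\bv$, the component of this vector along $\bn$ is $\al^2(\kappa_2K_\bn(y)|\bj|^{-4}+o(1))$. The other components are $O(\al^2)$, and they affect the azimuth of $\be_n$ only through the small factor $\be_n\cdot\bn$. This gives the angle of rotation and proves parts 1 and 2.

\emph{Step 3: derivatives.} Let primes denote derivatives with respect to $s$ at fixed time. We claim that for $s\in J$ and $t\le t_2$,
\begin{equation}\label{eq:der}
|E'|+|L'|+|I'|\lesssim1,\qquad|\theta'|\lesssim\al^{-1/2},\qquad|\ell'|\lesssim\Delta,\qquad|T'|\lesssim\Delta^{2/3},\qquad|E''|\lesssim\log\Delta .
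\end{equation}
The variation is bounded when $\Delta$ reaches $\Delta_0$, and we normalise it there. Let $m$ be the supremum of $|E'|+(|I'|+|\theta'|+|\ell'|)/\Delta+|T'|/\Delta^2$ up to $t_2$. The derivative of a term $\Delta^{-a}\tilde A$ is $O(m\Delta^{1-a})$. From~\eqref{eq:far} and~\eqref{eq:gron} we get
\begin{gather*}
|E'|\lesssim1+m/\Delta_0,\qquad|L'|\lesssim1+m/\Delta_0+\al^2(|I'|+|\theta'|),\qquad|T'|\lesssim1+m\Delta^{2/3},\\
|I'|\lesssim1+m\log\Delta,\qquad|\theta'|\lesssim(1+\al^{3/2}\Delta)(1+m\log\Delta),\\
|\ell'|\lesssim\Delta(1+m/\Delta_0+\al m)+m\log\Delta .
\end{gather*}
The constants do not depend on $\Delta_0$. Thus $m\lesssim1+m(\al+\Delta_0^{-1}\log\Delta_0)$, and $m$ is bounded.

We next remove the logarithm from $I'$ and $\theta'$. Let $B$ be one of the terms $\Delta^{-2}\tilde A$. The only part of $B'$ whose integral is not already bounded is $\ell'\partial_\ell B$, and
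\[
\ell'\partial_\ell B=\tfrac d{dt}(L^3B\ell')+O(\Delta^{-2}+\al^{3/2}\Delta^{-1}),\qquad L^3B\ell'=O(\Delta^{-1}).
\]
Subtract $L^3B\ell'$ from $I'$ and $\theta'$, and apply~\eqref{eq:gron} again. This gives the first derivatives in~\eqref{eq:der}.

These bounds keep the solution in the polydiscs up to time $t$ for complex $s$ within $c/\Delta(t)$ of $J$. So they hold for such $s$ as well. Since $\dot E'=O(\Delta^{-2})$, Cauchy's estimate gives $\dot E''=O(\Delta^{-1})$. This proves~\eqref{eq:der}, also for complex $s$ within $c\al^2$ of $J$.

The estimate of $m$ applies to any initial variation, since a variation of the total energy only adds a bounded term to $L'$. It applies to the second half of the excursion by running time backwards from the return. The flow preserves volume, so the inverse derivatives are also bounded by powers of $1/\al$. This proves part 3.

\emph{Step 4: the scale $\al^{-3/2}$.} Let $M\to\infty$ sufficiently slowly. The interval $J$ contains $\gtrsim\eta\al^{-1/2}/M$ disjoint subintervals, on each of which the range of $\vartheta$ has length $M\al^{-3/2}$. Since $|J|\to0$, one of them, $J_1$, has length $o(\al^{1/2})$. By~\eqref{eq:der}, any two solutions issued from $J_1$ satisfy $\delta I=o(\al^{1/2})$ and $\delta\theta=o(1)$ at time $t_2$.

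Apply~\eqref{eq:gron} with $f=O(\Delta^{-2})$ and $\delta L=O(\al^{4/3}+\Delta^{-2})$, where $\Delta$ is the smaller of its two values. It shows that $\delta I$ and $\delta\theta$ are $o(1)$ up to the time $t_3=\min_{J_1}\vartheta-t_1$. Between $t_3$ and the return, $y$ follows the flow of $\kappa_1\al^{3/2}X_\bj$ up to $o(1)$, by~\eqref{eq:sec}.

So the values of $y$ at the return trace out, up to $o(1)$, an orbit segment in $\cT$ whose length tends to infinity. By minimality, there is an interval $J_2\subset J_1$ on which this value is $\hat y+o(1)$ and the range of $\vartheta$ has length at least $\eta\al^{-3/2}$. The mean value theorem gives $s_0\in J_2$ such that $\sigma=\vartheta'(s_0)$ satisfies $\al^2|\sigma|\to\infty$.

\emph{Step 5: the scale $1$.} Put $s=s_0+\zeta/\sigma$, with $\zeta$ in a thin complex neighbourhood of a long fixed interval. Then $s-s_0=o(\al^2)$. At $s_0$ and time $t_2$ we have $E'\,d\cP/dE=\sigma+O(\al^{-4/3})$, with $d\cP/dE\asymp\al^{-10/3}$. By~\eqref{eq:der}, the differences from the solution $s_0$ at time $t_2$ satisfy
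\[
\delta E=O(\al^{10/3}),\qquad\delta\vartheta=\zeta+o(1),\qquad\delta I=o(\al^{1/2}),\qquad\delta\theta,\,\delta\ell=o(1).
\]
Advance the solution $s$ by the complex time $\zeta+o(1)$ which makes the two values of $T-\cP(E)$ equal. Then $\delta\ell=\zeta+o(1)$, and the bounds on $\delta E,\delta I,\delta\theta$ are unchanged.

On the way back we have $|\delta E|\lesssim\al^{10/3}+\Delta^{-2}$ and $|\delta L|\lesssim|\delta E|+\Delta^{-2}+\al^2(|\delta I|+|\delta\theta|)$. So~\eqref{eq:far} and~\eqref{eq:gron}, with $f=O(\Delta^{-2})$, give
\begin{equation}\label{eq:back}
|\delta I|+|\delta\theta|+|\delta\ell-\zeta|\lesssim\Delta^{-1}+o(1),\qquad|\delta T|\lesssim\Delta^{-1/3}.
\end{equation}
The complex solution thus reaches $\Delta=\Delta_0$. In the remaining bounded time, $y$ and $w$ move by $o(1)$ and~\eqref{eq:3b} holds up to $o(1)$. So it reaches $T=0$, at a point which is a bounded holomorphic function of $\zeta$. By Montel's theorem a subsequence converges.

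For real $\zeta$, the limit is a solution of $H_3$ with $E=O(\Delta^{-2})$ in the past. By Step~2 its limit $\xi_-$ is $\hat\xi$, so it lies on $\cC(\hat\xi)$. Its phase is $\ell=\text{const}+\zeta+O(1)$, with a bound independent of the length of the interval. Hence it winds twice around $\cC(\hat\xi)$. Letting $\Delta\to\infty$ in~\eqref{eq:back} shows that the limits of $y$ and $w$ do not depend on $\zeta$. The limit of $y$ is $\hat y$, by Step~4.
\end{proof}

\section{From transition chains to orbits: proof of Theorem~\ref{thm:main}}\label{sec:proof}

We may assume that all the prescribed eccentricities lie in $(0,1)$. We make our choices from the star outwards, and let $\al$ tend to $0$ last.

\paragraph{Planets $1,\dots,n-2$.} Apply Proposition~\ref{prop:inner} with $m=n-2$ to small neighbourhoods of the prescribed points. Cut the resulting solution into a list of \emph{visits} and \emph{waits}. Each wait has an axis $\bn$ and a duration $d$. If $n=2$ there are only visits. Fix $\eta>0$ so small that the visits still take place if the control is perturbed within $\{|\bj|\le1,\ \bj\cdot\bn>1-\eta\}$ and $w$ is subjected to further displacements of total size $\eta$.

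\paragraph{Planet $n-1$.} By Lemma~\ref{lem:kozai}, we can insert \emph{moves} into the list so that $y$ has the prescribed value at each visit, and satisfies $\bj\cdot\bn>1-\eta/2$ at each wait. Up to a small error, this persists if the initial point and the axes of the moves are slightly changed.

\paragraph{Planet $n$.} Each item of the list now requires a value of $\bj_n$. For a visit it is the prescribed one. For a wait or a move it is, say, half the axis. Proposition~\ref{prop:chain} gives a large $G$ and a transition chain which passes as close as we wish to these values, in order and at distinct passages.

Let $\bn_k$ be the direction of the outgoing $\bj_n$ of the $k$th passage. If this passage corresponds to a move, let $y^{(k+1)}$ be the image of $y^{(k)}$ under that move, taken with axis $\bn_k$. Otherwise let $y^{(k+1)}=y^{(k)}$. For almost every $y^{(0)}$, each $y^{(k)}$ is $\bn_k$-generic. Fix such a point close to the planned one. At a wait, $\bj\cdot\bn_k$ is constant on the torus of $y^{(k)}$, so the whole torus lies in $\{\bj\cdot\bn>1-\eta\}$.

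\paragraph{The waiting times.} Since $K_{\bn_k}(y^{(k)})\ne0$, the values of $\tau_k$ for which Proposition~\ref{prop:shadow} produces the rotation of $\be_n$ required by the chain form an arithmetic progression. We choose $\tau_k$ in this progression as follows.
\begin{itemize}
\item At a visit with prescribed semimajor axis $a$, take $\tau_k=Aa^{3/2}+O(1)$, where $A$ is a large constant.
\item At a wait of duration $d$, take $\tau_k=d/\lambda+O(1)$, where $\lambda$ is a small constant chosen after $A$.
\item Otherwise take the least positive value.
\end{itemize}
Choose the $a_i^0$ so that the rates in~\eqref{eq:sec} are $\lambda$ times those given by Proposition~\ref{prop:inner}. Outside the waits, $w$ then moves by $O(\lambda)$ in total. During the waits it follows the planned solution, within the tolerance $\eta$. We apply Proposition~\ref{prop:nf} on a neighbourhood of the planned solution, of the finitely many tori of the $y^{(k)}$, and of the ellipses described by $D$.

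\paragraph{Shadowing.} Start from a family of arcs at the incoming data of the first passage. It is obtained by parametrising $\cC(\xi_-)$ and correcting $L$ by $O(\al^2)$. Apply Proposition~\ref{prop:shadow} once for each passage. For arbitrarily small $\al$, this gives a real solution of $H_*$ which follows the whole chain.

Consider the middle third of an excursion corresponding to a visit. There $w$ and $\bj_n$ are close to their targets. Since $A$ is large, $\be_n$ makes a full turn, so at some time it is close to its target. By minimality, $y$ comes close to $y^{(k)}$ within a further time $O(\al^{-3/2})$, during which the other ellipses move by $o(1)$. Moreover, $a_{n+1}$ is a fixed constant times $(\tau_k\al^{-2})^{2/3}(1+o(1))$. After a rescaling of length and time, it is close to its target at every visit. Finally, \eqref{eq:hier} holds because $L=1+O(G^{-6})$, $R\gtrsim G^2$, the $|\bj_i|$ are bounded below and $\al$ is small.

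It remains to restore the remainder of Proposition~\ref{prop:nf}. The total time is $O(\al^{-2})$. So $L_1,\dots,L_{n-1}$ change by $O(\al^{r-2})$, and the other variables of $H_*$ obey its equations up to $O(\al^{r-2})$. By part 3 of Proposition~\ref{prop:shadow}, the derivative of the flow along our solution is $O(\al^{-C'})$. The exponent $C'$ depends on the number of passages but not on $r$. If $r$ was chosen large enough, variation of constants shows that the true solution with the same initial data stays $o(1)$-close to ours.

All the inequalities of the theorem are strict and concern a compact time interval. They therefore hold on an open set of solutions. \qed

\end{document}
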